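\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Plo}{P_{lo}}
\newcommand{\Phigh}{P_{hi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title[KP-I above the scaling regularity]{Global well-posedness of the KP-I equation above the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The scale-invariant Sobolev space of the KP-I equation on the plane is $\dot H^{-1/2,0}$, whereas local well-posedness in $H^{s,0}$ is known for $s>1/2$. We show that for $-1/2<s\le 0$ every real datum in $H^{s,0}$, of any size, has a global solution. More precisely, the equation is globally well-posed in a Galilean invariant space $M^s$ which contains $H^{s,0}$ and has the same scaling. The exponent $-1/2$ is sharp. The proof combines a bilinear $X^{s,b}$ estimate for the one-dimensional Schr\"odinger equation with a monotonicity formula which compares the KP-I flow to iterated Darboux transforms.
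\end{abstract}

\maketitle

\section{Introduction}

Let $u=u(t,x,y)$ be a real field on $\R\times\R^2$, and let $V:=\partial_x^{-1}\partial_y$ be the Fourier multiplier with symbol $\eta/\xi$. The Cauchy problem for the KP-I equation is
\begin{equation}\label{kp}
u_t+u_{xxx}+6uu_x=3Vu_y;\quad u(0)=u_0.
\end{equation}
Let $\cH$ be the space of real functions with $u,Vu\in H^\infty(\R^2)$. By a \emph{classical solution} we mean a solution in $C(\R;\cH)$. Each $u_0\in\cH$ has a unique classical solution (see Lemma \ref{classical}), which we write as $\Phi_tu_0$. Our aim is to find the lowest regularity to which the flow $\Phi$ extends continuously.

Regularity is usually measured by the norms $\|u\|_{H^{s,0}}:=\|\langle\xi\rangle^s\hat u\|_2$, which respect the Galilean symmetry $\eta\mapsto\eta+c\xi$. The scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ makes $s=-1/2$ critical. For KP-II, where the right-hand side of \eqref{kp} has the opposite sign, iteration in $X^{s,b}$ type spaces gives global well-posedness in $L^2$ \cite{bourgain} and local well-posedness down to the critical regularity \cite{hhk}. For KP-I the resonance function vanishes on a hypersurface. This is one of the situations which Tao \cite{tao:mult} proposed as a target for multilinear convolution estimates, but Molinet, Saut and Tzvetkov \cite{mst:ill} showed that Picard iteration fails in every anisotropic Sobolev space.

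Energy methods give global solutions for sufficiently regular data \cite{mst:global}, \cite{kenig}. By combining them with short-time $X^{s,b}$ estimates, Ionescu, Kenig and Tataru \cite{ikt} proved global well-posedness in the energy space. Local well-posedness in $H^{s,0}$ was then obtained for $s\ge1$ in \cite{gpw}, for $s>3/4$ in \cite{gm}, and for $s>1/2$ by Guo \cite{guo} and by Kinoshita, Sanwal and Schippa \cite{kss}. Already the case of $L^2$ is posed as an open problem in \cite{gpw}, \cite{guo}.

In this paper we reach the critical exponent, globally in time and for large data. Introduce the frequency co-ordinates
$$p:=\frac12\Big(\frac\eta\xi+\xi\Big),\quad q:=\frac12\Big(\frac\eta\xi-\xi\Big),$$
in which $\xi=p-q$, $\eta=p^2-q^2$, and the dispersion relation is $4(p^3-q^3)$. For an interval $J$, let $u_J$ be the Fourier restriction of $u$ to the box $\{p,q\in J\}$. For $s\le0$ set
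$$\|u\|_{M^s}:=\sup_{|J|\ge1}|J|^s\|u_J\|_2,$$
and let $M^s$ be the completion of $\cH$ in this norm. The boxes are the images of a single region $|\xi|+|\eta/\xi|\le1$ under scalings and Galilean transformations. Since $|\xi|\le|J|$ on a box, we have
$$H^{s,0}\subset M^s;\quad M^0=L^2.$$
In the other direction, $(1+|\xi|+|\eta/\xi|)^{s'}\hat u\in L^2$ whenever $u\in M^s$ and $s'<s$.

\begin{theorem}\label{main}
Let $-1/2<s\le0$. Then $\Phi$ has a unique jointly continuous extension $\Phi:\R\times M^s\to M^s$. The maps $\Phi_t$ form a group, and
\begin{equation}\label{global-bound}
\sup_{t\in\R}\|\Phi_tu_0\|_{M^s}\lesssim\|u_0\|_{M^s}(1+\|u_0\|_{M^s})^{\frac{2|s|}{1+2s}}.
\end{equation}
In particular, if a sequence of data in $\cH$ converges in $H^{s,0}$, then the classical solutions converge in $M^s$, uniformly on every bounded time interval.
\end{theorem}

The range of $s$ is sharp except possibly for the endpoint:

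\begin{proposition}\label{sharp}
There are classical solutions $u_N$, $u$ such that $u_N(0)\to u(0)$ in $H^{s,0}$ for every $s<-1/2$, while $u_N(1)$ does not converge to $u(1)$ even in the sense of distributions.
\end{proposition}

As in \cite{kv}, uniqueness in Theorem \ref{main} means uniqueness as a limit of classical solutions. For $s<0$ and data in $H^{s,0}$ the solution is obtained in $M^s$, which is the space our conservation laws control. We do not show that it stays in $H^{s,0}$.

The proof uses the Lax pair of \eqref{kp} (see \cite{dryuma}), one half of which is the Schr\"odinger equation
\begin{equation}\label{lax-y}
i\psi_y+\psi_{xx}+u\psi=0
\end{equation}
with $y$ as the time variable. We apply the $X^{s,b}$ method to \eqref{lax-y} at a fixed time $t$, rather than to \eqref{kp}. In Sections \ref{xsb-sec} and \ref{schro-sec} we construct solutions $\psi\approx e^{zx+iz^2y}$ for potentials in $M^s$. These are the Jost solutions of the inverse scattering theory of \cite{manakov}, \cite{fa}, \cite{zhou}. As our potentials are long range, we put the low frequencies into an exponential, in the spirit of the gauge transform in \cite{tao:bo}. In Section \ref{darboux-sec} we deduce conservation laws at the regularity $M^s$, analogous to the one-dimensional ones in \cite{kvz}, \cite{kt}.

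For continuity we follow the strategy of commuting flows due to Killip and Vi\c{s}an \cite{kv}: approximate $\Phi$, uniformly on bounded sets, by better behaved maps which commute with it. (It is remarked in \cite{kss} that this strategy had not been carried beyond one dimension.) Our approximations are iterates of the classical binary Darboux transform \cite{ms}. The view of such transforms as discrete flows of the KP hierarchy goes back to Miwa \cite{miwa}.

The error in this approximation is not small at a fixed time, because resonant interactions of very high frequencies feed the low frequencies. In one dimension such errors have been handled by local smoothing estimates for the difference of the two flows \cite{bkv}, \cite{hgkv}. The main new observation here is that, for the unknown $\log\int_{-\infty}^x|\psi|^2$, the only large term in the error has a sign. It is therefore controlled by its own integral over a horizontal strip, and that integral is the increment of a small quantity. This is carried out in Sections \ref{strip-sec}--\ref{average-sec}. We finish the proof of Theorem \ref{main} in Section \ref{strong-sec}, and prove Proposition \ref{sharp} in Section \ref{sharp-sec}.

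\section{Notation}

Until the end of Section \ref{strong-sec} we fix $-1/2<s<0$ and the exponents
$$\gamma:=s+\tfrac12,\quad\delta:=\tfrac\gamma{100},\quad b:=\tfrac12-10\delta,\quad\beta:=\tfrac12+\delta.$$
The constants in the symbols $\lesssim$, $\sim$, $O()$ may depend on $s$. The Fourier transform in $(x,y)$ is unitary, and functions of $p,q$ also denote the corresponding multipliers. Note that $\eta+\xi^2=2\xi p$, that $d\xi\,d\eta=2|p-q|\,dp\,dq$, and that the reflection $(\xi,\eta)\mapsto-(\xi,\eta)$ interchanges $p$ and $q$.

We let $\Plo$ and $\Phigh$ be the sharp projections to $|\xi|\le1$ and $|\xi|>1$, and write $T_\sigma f(x,y):=f(x-\sigma,y)$. We call a function \emph{tame} if it lies in $\C+H^\infty(\R^2)$.

We need some weaker versions of the $M^s$ norm, in which distant boxes count for less. Put $\langle J\rangle:=|J|+\operatorname{dist}(0,J)$ and
$$\|u\|_{(r)}:=\sup_{|J|\ge1}|J|^{-r}\langle J\rangle^{-\delta}\|u_J\|_2;\quad\|u\|_*:=\|u\|_{(-s)};\quad\|u\|_{**}:=\|u\|_{(b)}.$$
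These norms are also used for complex $u$, and are invariant under conjugation and translation. We let $\overline M^s$ be the space of all real $u$ with $\|u\|_{M^s}<\infty$. We call $u$ \emph{small} if $\|u\|_{M^s}\le\eps_0$, where $\eps_0>0$ is sufficiently small depending on $s$.

For $z=\kappa+ic$ with $\kappa\ge1$ we define the symmetry
$$S_zu(x,y):=\kappa^{-2}u(x/\kappa+2cy/\kappa^2,y/\kappa^2).$$
It moves $(p,q)$ to $((p+c)/\kappa,(q+c)/\kappa)$ and multiplies $L^2$ norms by $\kappa^{-1/2}$.

\section{Basic properties}

From the definitions we have
\begin{equation}\label{scaling}
\|S_zu\|_*\le\|S_zu\|_{M^s}\le\kappa^{-\gamma}\|u\|_{M^s};\quad\|u\|_{M^s}\le\kappa^{1/2}\|S_\kappa u\|_{M^s}.
\end{equation}
Since $S_\kappa\Phi_t=\Phi_{\kappa^3t}S_\kappa$, any bounded set of data can be rescaled to be small. Summing over dyadic intervals centred at the origin, we also have
\begin{equation}\label{hilbert}
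\|(1+|p|+|q|)^{-a}\hat u\|_2\lesssim\|u\|_{(r)}\quad\hbox{for }a>r+\delta.
\end{equation}

A sequence in $\overline M^s$ converges \emph{weakly} if it is bounded and converges in distributions. It then converges weakly in the Hilbert space on the left of \eqref{hilbert} with $a=b$; note that test functions are dense in the dual of this space, since $b<1/2$. Closed balls of $\overline M^s$ are compact and metrizable for this convergence. We say that $u_n\to u$ \emph{on boxes} if the sequence is bounded and $\|(u_n-u)_J\|_2\to0$ for each $J$. Truncating $\hat u$ to $\{|\xi|\ge1/n,\ |p|,|q|\le n\}$, we see that each $u\in\overline M^s$ is a limit on boxes of elements of $\cH$ of no larger norm. We also see that $u\in M^s$ if and only if $|J|^s\|u_J\|_2\to0$ as $\langle J\rangle\to\infty$.

\begin{lemma}[Classical solutions]\label{classical}
Each $u_0\in\cH$ has a unique classical solution. Its $L^2$ norm is constant.
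\end{lemma}

\begin{proof}
Write $H^{j,0}=L^2_yH^j_x$. Theorem 1.1(a) of \cite{ikt} states (after a change of normalization) that if $u_0,Vu_0\in H^{j,0}$ for all $j$, then there is a unique global solution with $u,Vu\in C(\R;H^{j,0})$ for all $j$. It conserves the $L^2$ norm. In particular $u_y\in H^{j,0}$ and $\partial_x^ju\in L^\infty$, locally uniformly in time.

Suppose that $u,\ldots,\partial_y^nu$ are locally bounded in every $H^{j,0}$, for some $n\ge1$. Let $u^h$ be the translate of $u$ by $h$ in $y$, and put $d:=(u^h-u)/h$ and $w:=\partial_y^nd$. Then
$$w_t+w_{xxx}-3Vw_y+3\partial_x((u+u^h)w)=-3\sum_{i<n}\binom ni\partial_x\big(\partial_y^{n-i}(u+u^h)\,\partial_y^id\big).$$
Using $\|f\|^2_{L^\infty_yH^{j+1}_x}\lesssim\|f\|_{H^{j+2,0}}\|f_y\|_{H^{j,0}}$ with $f=\partial_y^id$, we bound the right-hand side in $H^{j,0}$ by $O(1+\|w\|_{H^{j,0}})$. The energy estimate in $H^{j,0}$ then bounds $w$ uniformly in $h$. By induction $u$ is locally bounded in $H^\infty$, and Duhamel's formula for $u$ and $Vu$ gives $u\in C(\R;\cH)$.
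\end{proof}

\section{$X^{s,b}$ estimates}\label{xsb-sec}

We shall solve \eqref{lax-y} in the spaces
$$\|f\|_{X^a}:=\|\Lambda^a\hat f\|_2,\quad\Lambda:=1+|\xi|+|\eta+\xi^2|.$$
For $a\ge0$ this is the intersection of the Schr\"odinger spaces $X^{a,0}$ and $X^{0,a}$, that is
\begin{equation}\label{x-equiv}
\|f\|_{X^a}\sim\|f\|_{L^2_yH^a_x}+\|e^{-iy\partial_x^2}f\|_{H^a_yL^2_x}.
\end{equation}
The following estimate explains the choice of the space $M^s$: two Schr\"odinger waves with frequencies in a given interval only see the part of the potential in one box.

\begin{proposition}[Bilinear estimate]\label{bilinear}
Let $0\le r<\frac12-\delta$ and $a>\frac38+\frac r4+\delta$. Then
$$\Big|\int wf_1\overline{f_2}\Big|\lesssim\|w\|_{(r)}\|f_1\|_{X^a}\|f_2\|_{X^a}.$$
In particular this holds for $(r,a)=(-s,b)$ and for $(r,a)=(b,\beta)$.
\end{proposition}

\begin{proof}
We use Schur's test and the Cauchy-Schwarz estimate as in \cite[Section 3]{tao:mult}. Restrict $\hat f_j$ to $\Lambda\sim L_j$ and $\hat w$ to $|\xi|\sim N$, with $L_1,L_2\ge1$ and $N>0$ dyadic. By conjugation we may take $L_1\le L_2$. If $\xi_1$ lies in an interval $I$ of length $N$, then $\xi_2=\xi_1+\xi$ lies in a bounded dilate of $I$. By orthogonality it thus suffices to treat a single $I$.

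The modulations of $f_2$ and $f_1$ differ by
$$\eta+\xi^2+2\xi\xi_1=2\xi(p+\xi_1),$$
so that $p=-\xi_1+O(L_2/N)$. Hence only $w_J$ contributes, for an interval $J$ with $|J|\sim\max(N,L_2/N)$ and $\langle J\rangle\lesssim L_1|J|$. For fixed $(\xi,\eta)$, the frequency $(\xi_1,\eta_1)$ ranges in a set of measure $O(L_1\min(N,L_2/N))$. By Cauchy-Schwarz this block contributes at most
$$(L_1L_2)^{1/2}L_1^\delta\max(N,L_2/N)^{r+\delta-\frac12}\|w\|_{(r)}\|f_1\|_2\|f_2\|_2,$$
up to a constant. The coefficient sums in $N$ to $O(L_1^{\frac12+\delta}L_2^{\frac14+\frac{r+\delta}2})$. After division by $(L_1L_2)^a$ this is summable over $L_1\le L_2$.
\end{proof}

Factors which are smooth in $x$ are easier to handle. Write
$$n_f(\xi):=\|\langle\eta\rangle^\beta\hat f(\xi,\cdot)\|_{L^2_\eta}.$$

\begin{lemma}[Low frequency factors]\label{low}
We have
\begin{align}
\|fg\|_{X^a}&\lesssim\|\langle\xi\rangle^2n_f\|_{L^1}\|g\|_{X^a}\quad\hbox{for }|a|\le\beta,\label{low-1}\\
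\|(\Plo f)g\|_{X^{-b}}&\lesssim\|f\|_{X^{-b}}\|g\|_{X^\beta},\label{low-2}\\
n_{f\overline g}(\xi)&\lesssim\langle\xi\rangle^2\|f\|_{X^\beta}\|g\|_{X^\beta}.\label{low-3}
\end{align}
Also, bounded Lipschitz functions of $y$ are multipliers on $X^a$ for $0\le a\le1$.
\end{lemma}

\begin{proof}
Since $\Lambda(\xi+\xi_0,\eta)\lesssim\langle\xi_0\rangle^2\Lambda(\xi,\eta)$, multiplication by $e^{ix\xi_0}$ has norm $O(\langle\xi_0\rangle^2)$ on $X^a$ for $|a|\le1$. By Fourier inversion in $x$, this reduces \eqref{low-1} and \eqref{low-2} to the case when the first factor is a function of $y$ alone, lying in $H^\beta(\R)$ or $H^{-b}(\R)$ respectively. It also reduces \eqref{low-3} to $\xi=0$. Functions of $y$ commute with the unitary group $e^{-iy\partial_x^2}$. All the claims now follow from \eqref{x-equiv}, duality, and the one-dimensional law $H^\beta\cdot H^a\subset H^a$ for $|a|\le\beta$.
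\end{proof}

\section{Estimates related to the Schr\"odinger equation}\label{schro-sec}

We look for solutions to \eqref{lax-y} of the form
\begin{equation}\label{ansatz}
\psi_z=e^\Gamma(1+\nu);\quad\Gamma=zx+iz^2y+\Theta,
\end{equation}
where $m:=\Theta_x$ has low frequency and $\nu$ has high frequency. The operator $L_z:=i\partial_y+\partial_x^2+2z\partial_x$ has symbol $2i\xi(z+ip)$. Put $R_z:=\frac1{2(z+ip)}$. A computation shows that \eqref{lax-y} holds provided that $L_z\Theta=-\Plo(u+g)$ and $L_z\nu=-\Phigh(u+g)$, where
\begin{equation}\label{g-eq}
g=m^2(1+\nu)+(\Phigh u-\Plo g)\nu+2m\nu_x.
\end{equation}
We thus regard \eqref{g-eq} as an equation for $g$, with
\begin{equation}\label{m-nu}
m:=-R_z\Plo(u+g);\quad\nu:=-\partial_x^{-1}R_z\Phigh(u+g).
\end{equation}

\begin{proposition}[Jost solutions]\label{jost}
Let $\Re z>1/2$ and $|\Im z|<1$, and let $u$ lie in a sufficiently small complex ball for the norm $\|\cdot\|_*$. Then \eqref{g-eq} has a unique solution $g$ in a small ball of $X^{-b}$. It is analytic in $(z,u)$, and uniformly in $z$ we have
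\begin{equation}\label{jost-est}
\|g\|_{X^{-b}}\lesssim\|u\|_*^2;\quad\|\langle p\rangle^{1-b}\hat m\|_2+\|\nu\|_{X^{1-b}}\lesssim\|u\|_*.
\end{equation}
The quantity
$$A(z,u):=\int m^2(1+\nu)+\int(\Phigh u)\nu$$
is analytic and $O(\|u\|_*^2)$. If $u_n$ are small and converge weakly to $u$, then $m_n\to m$ and $\nu_n\to\nu$ in $L^2_{loc}$.
\end{proposition}

\begin{proof}
For $|\xi|\le1$ we have $\Lambda\sim\langle\eta\rangle\lesssim\langle p\rangle\sim1+|p|+|q|$. For $|\xi|>1$ we have $\Lambda\sim|\xi|\langle p\rangle\gtrsim1+|p|+|q|$. By \eqref{hilbert} it follows that $\Phigh u$ and its conjugate are $O(\|u\|_*)$ in $X^{-b}$, and that
$$\|\langle p\rangle^{1-b}\hat m\|_2+\|\nu\|_{X^{1-b}}\lesssim\|u\|_*+\|g\|_{X^{-b}}.$$
Now estimate the right-hand side of \eqref{g-eq} in $X^{-b}$. For $(\Phigh u)\nu$ we use Proposition \ref{bilinear}, for $(\Plo g)\nu$ we use \eqref{low-2}, and for the terms containing $m$ we use \eqref{low-1}, noting that $\nu_x\in X^{-b}$. Thus the right-hand side is a bounded polynomial in $(u,g)$ with no constant or linear term, and is analytic in $z$. The contraction principle gives all the claims but the last.

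For the last claim, let $g_n$ converge weakly in $X^{-b}$ along a subsequence. Multiplication by a test function is compact from $X^\beta$ to $X^b$. Hence $m_n$, $\overline{m_n}$ and $\nu_n$ converge strongly in $X^b$ after such a multiplication, while $m_n$ is bounded in $L^\infty$. The factors $\overline{\Phigh u_n}$, $\overline{\Plo g_n}$ and $\partial_x\nu_n$ converge weakly in $X^{-b}$. We may therefore pass to the limit in \eqref{g-eq}, and uniqueness identifies the limit.
\end{proof}

Now let $u\in\cH$ be small. The map $u\mapsto g$ is analytic and commutes with translations. Hence $g,m,\nu$ lie in $H^\infty$ and depend smoothly on $u$, with bounds uniform in $z$. The same is then true of $Vm$. We define $\Theta$ by $\nabla\Theta=(m,Vm)$ and $\Theta(0,0)=0$, and obtain a smooth solution \eqref{ansatz} to \eqref{lax-y} which is analytic in $z$. Since low and high frequencies are orthogonal on each horizontal line, we have $A(z,u)=\int g$. For the same reason, Lemma \ref{low} gives
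\begin{equation}\label{half-plane}
\Big|\int\Xi(y)g\Big|\lesssim\|\Xi\|_{C^1}\|u\|_*^2.
\end{equation}

Unless we say otherwise we take $z=1$, and write $\psi=\psi[u]$. From \eqref{jost-est} we have $\|m\|_\infty+\|\nu\|_{L^\infty_yL^2_x}\lesssim\|u\|_*$. We shall often use the formula
\begin{equation}\label{shift}
T_\sigma\psi=e^\Gamma e^{-\sigma-I_\sigma}(1+T_\sigma\nu);\quad I_\sigma:=\int_0^\sigma T_{\sigma'}m\ d\sigma'.
\end{equation}
It shows that
\begin{equation}\label{F-def}
F=F[u]:=\int_{-\infty}^x|\psi|^2=e^{2\Re\Gamma}\rho,\quad\rho:=\int_0^\infty|e^{-\sigma-I_\sigma}(1+T_\sigma\nu)|^2\ d\sigma,
\end{equation}
where $\rho\sim1$ is tame. Thus $F$ never vanishes, although $\psi$ may.

The potential can be recovered from its Jost solution at a fine scale:

\begin{lemma}[Recovering the potential]\label{recover}
Let $u\in\cH$ be small and $\kappa\ge1$. Let $m,\nu,g$ be the functions associated to $S_\kappa u$, and put $w:=-2S_\kappa^{-1}(m+\nu_x)$. Then $\|w-u\|_{**}\lesssim\kappa^{-\delta}$.
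\end{lemma}

\begin{proof}
We have
$$w-u=-\frac{ip}{\kappa+ip}u+2S_\kappa^{-1}R_1g.$$
The first multiplier is $O((\langle J\rangle/\kappa)^\delta)$ on the box of $J$, which is acceptable. For the second term we claim that
\begin{equation}\label{Rg}
\|(R_1g)_J\|_2\lesssim\kappa^{-2\gamma}|J|^b
\end{equation}
for intervals of every length. This gives the bound $\kappa^{\frac12-b-2\gamma}\le\kappa^{-\delta}$ as desired.

For $|J|\ge1$, \eqref{Rg} follows from \eqref{scaling}, \eqref{jost-est} and $\Lambda^b/\langle p\rangle\lesssim\langle\xi\rangle^b$. For $|J|\le1$ we have $|\xi|\le1$. Integrate \eqref{g-eq} against $e^{-i(x\xi+y\eta)}$, which is a multiplier on $X^b$ of norm $O(\langle\eta\rangle^b)$, and integrate by parts in the last term. This gives $|\hat g|\lesssim\kappa^{-2\gamma}\langle\eta\rangle^b$, so that $|\widehat{R_1g}|\lesssim\kappa^{-2\gamma}$. Since the box has area $O(|J|^3)$, we obtain \eqref{Rg}.
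\end{proof}

\section{Darboux transforms and conservation laws}\label{darboux-sec}

The algebraic properties of $\psi$ are easiest to check when $z$ is very large, and then follow for $z=1$ by analytic continuation.

Let $u\in\cH$. If $\Re z$ is large depending on $u$, the Riccati equation\footnote{This is the Miura transform for KP; cf.\ \cite{km} for its use in the case of KP-II.}
\begin{equation}\label{riccati}
\mu=-R_z(u+\mu^2)
\end{equation}
has a solution $\mu_z$ which is $O(1/\Re z)$ in every $H^n$, by iteration. It is the only solution in $L^2$ with $\|\mu\|_\infty\le\frac12\Re z$. Solutions $\mu\in H^\infty$ of \eqref{riccati} correspond to non-vanishing solutions of \eqref{lax-y} with $\psi_x/\psi=z+\mu$, and $\mu$ determines $\psi$ up to a constant factor.

We write $u\approx u'$ if for each fixed $\Im z$ we have $\int\mu_z[u]^2=\int\mu_z[u']^2$ for all large $\Re z$. To compare such integrals we use the following observation. An integrable function $f$ on $\R^2$ which is the divergence of an $L^2$ vector field has mean zero, because $\hat f$ is continuous and $\hat f/|(\xi,\eta)|\in L^2$.

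Let $u$ be small and $z$ be large and real. By \eqref{m-nu}, $m$ and $\nu$ are $O(1/z)$ in every $H^n$, so $\psi_z$ is the solution corresponding to $\mu_z$. Moreover $g-\mu_z^2=L_z(\log(1+\nu)-\nu)$, whence $A(z,u)=\int\mu_z^2$. The symmetries $S_z$ respect \eqref{riccati} and hence the relation $\approx$. By analytic continuation we conclude that
\begin{equation}\label{A-inv}
A(1,S_zu)=A(1,S_zu')\quad\hbox{whenever $u\approx u'$ are small and $\Re z\ge1$.}
\end{equation}

The second half of the Lax pair is
\begin{equation}\label{lax-t}
\psi_t+4\psi_{xxx}+6u\psi_x+3u_x\psi-3i(Vu)\psi=0.
\end{equation}
Equation \eqref{kp} says that the operators in \eqref{lax-y} and \eqref{lax-t} commute.

\begin{lemma}[Time evolution]\label{time}
If $u$ is a classical solution then $u(t)\approx u(0)$. If $u(t)$ is small for all $t$, then after multiplication by a function of $t$ the Jost solution $\psi[u(t)]$ solves \eqref{lax-t}, and
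\begin{equation}\label{F-t}
F_x=|\psi|^2;\quad F_y=-2\Im\overline\psi\psi_x;\quad F_t=12|\psi_x|^2-4\partial_x^2|\psi|^2-6u|\psi|^2.
\end{equation}
\end{lemma}

\begin{proof}
Work on a compact time interval, with $\Re z$ large, and let $\psi$ correspond to $\mu=\mu_z$. Write the left-hand side of \eqref{lax-t} as $\lambda\psi$; then $\lambda_x\in H^\infty$. As $\lambda\psi$ solves \eqref{lax-y}, we have $L_z\lambda+2\mu\lambda_x=0$, and so $\lambda_x=-2R_z(\mu\lambda_x)$. This forces $\lambda_x=0$, and then $\lambda_y=0$. Eliminating $u$ from the equation $\lambda_x=0$ by \eqref{riccati}, we obtain
$$\mu_t=-\mu_{xxx}+6(2z\mu+\mu^2)\mu_x+6i\mu_xV\mu+3V\mu_y.$$
Each term on the right integrates to zero against $\mu$. Hence $u(t)\approx u(0)$.

For small $u$ we have shown that $\psi_z$ and its image under the operator in \eqref{lax-t} are linearly dependent functions of $(x,y)$ for large real $z$. By analyticity the same is true for $z=1$. This gives \eqref{lax-t} after normalizing, and \eqref{F-t} follows on integrating from $x=-\infty$.
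\end{proof}

For small $u\in\cH$ and $\kappa\ge1$, let
$$\phi(x,y):=\psi[S_\kappa u](\kappa x,\kappa^2y);\quad G:=\int_{-\infty}^x|\phi|^2;\quad\Omega:=\int_{-\infty}^x\overline\phi\psi.$$
Thus $\phi$ is a second solution to \eqref{lax-y}, which resembles $e^{\kappa x+i\kappa^2y}$. We define the \emph{Darboux transform} of $u$ by
$$B_\kappa u:=T_{-2/\kappa}(u+2\partial_x^2\log G).$$
Its linearization at zero is the multiplier
$$e^{2i\xi/\kappa}\frac{(\kappa-ip)(\kappa+iq)}{(\kappa+ip)(\kappa-iq)}=\exp\Big(\frac{2i}{3\kappa^3}(p^3-q^3)+\ldots\Big),$$
so one expects $B_\kappa$ to be close to $\Phi_\tau$, where throughout
$$\tau:=\frac1{6\kappa^3}.$$

\begin{lemma}[Darboux transform]\label{darboux}
Let $u\in\cH$ be small.
\begin{itemize}
\item[(i)] We have $B_\kappa u\in\cH$. The path $\kappa\mapsto B_\kappa u$ is continuous in $L^2$, and tends to $u$ as $\kappa\to\infty$.
\item[(ii)] If $u_n\in\cH$ are small and converge weakly, then $B_\kappa u_n$ converges in distributions.
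\item[(iii)] We have $B_\kappa u\approx u$. If $\kappa\ge2$ and $B_\kappa u$ is small, then $F[B_\kappa u]$ is a positive constant multiple of $T_{-2/\kappa}(F-|\Omega|^2/G)$.
\item[(iv)] $B_\kappa$ maps small classical solutions to classical solutions.
\end{itemize}
\end{lemma}

\begin{proof}
The function $r[u]:=\partial_x\log F=2+2\Re m+\partial_x\log\rho$ is tame and depends smoothly on $u$. As $Vr_x=r_y$, this gives (i) apart from the limit. The map $v\mapsto r[v]-2$ commutes with translations and is Lipschitz from a small ball of some $H^n$ to $L^2$, so $\|\partial_xr[v]\|_2\lesssim\|v_x\|_{H^n}$. Taking $v=S_\kappa u$ we get $\|\partial_x^2\log G\|_2=O(1/\kappa)$, which proves (i). Part (ii) follows from the formula for $r$, \eqref{F-def}, and Proposition \ref{jost}.

Now we prove (iii). Put $u':=u+2\partial_x^2\log G$. Let $\tilde\psi$ be a solution to \eqref{lax-y} which decays exponentially as $x\to-\infty$, and let $\tilde\Omega:=\int_{-\infty}^x\overline\phi\tilde\psi$. One checks that $\phi/G$ solves \eqref{lax-y} with potential $u'$. Using $i\tilde\Omega_y+\tilde\Omega_{xx}=2\overline{\phi_x}\tilde\psi$, one finds that the same is true of
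$$\psi':=\tilde\psi-\phi\tilde\Omega/G.$$
Take $\tilde\psi$ to correspond to $\mu_z[u]$, with $\Re z$ large. By \eqref{shift}, $\phi\tilde\Omega/(G\tilde\psi)$ is tame, with all norms $O(1/\Re z)$. Thus $\psi'=e^\lambda\tilde\psi$ with $\lambda$ tame and of the same size, and so $\psi'$ corresponds to $\mu_z[u']=\mu_z[u]+\lambda_x$. Subtracting the equations for $\log\psi'$ and $\log\tilde\psi$, we get
$$\mu_z[u']^2-\mu_z[u]^2=-L_z\lambda-2\partial_x(\partial_x\log G).$$
The right-hand side is the divergence of an $L^2$ field, so $u'\approx u$.

Suppose that $u'$ is small, and take $\tilde\psi=\psi_z[u]$. Then $\psi'$ is a constant multiple of $\psi_z[u']$ for large real $z$, and hence for $z=1$. Also $\int_{-\infty}^x|\psi'|^2=F-|\Omega|^2/G$, by differentiation. This is not identically zero, since $\psi$ and $\phi$ decay at different rates and so are not proportional. This proves (iii).

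For (iv), normalize $\phi$ by Lemma \ref{time} and scaling, so that $G$ and $\phi$ obey \eqref{F-t}. From \eqref{F-t} and \eqref{lax-y} we find
$$G_{xt}+G_{xxxx}+6uG_{xx}=3G_{yy};\quad G_x(G_t+4G_{xxx}+6uG_x)=3G_{xx}^2+3G_y^2.$$
Hence $f:=\log G$ obeys $f_{xt}+f_{xxxx}+6f_{xx}^2+6uf_{xx}=3f_{yy}$. Applying $2\partial_x$ and adding \eqref{kp}, we see that $u+2f_{xx}$ solves \eqref{kp}.
\end{proof}

We now extract coercive conserved quantities. Symmetrizing in $p$ and $q$, we find that the quadratic part of $A(1,u)$ is $\frac14\int|\hat u|^2/((1+ip)(1+iq))$. For small $u\in\overline M^s$ and $z=\kappa+ic$ with $\kappa\ge1$, we define
$$\alpha_z(u):=4\Re\int_\kappa^\infty A(1,S_{\lambda+ic}u)\ \frac{d\lambda}\lambda.$$
The quadratic part of $\alpha_z$ is then
$$Q_z(u):=\int\frac{\arctan\frac{p+c}\kappa-\arctan\frac{q+c}\kappa}{p-q}|\hat u|^2\ d\xi\,d\eta.$$
The weight here is positive and $O(1/(\kappa+|p+c|+|q+c|))$, and it is $\gtrsim1/\kappa$ on the box of $[-c-\kappa,-c+\kappa]$. Since $\gamma>0$, this gives
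\begin{equation}\label{Q-equiv}
\sup_z\kappa^{2\gamma}Q_z(u)\sim\|u\|_{M^s}^2.
\end{equation}
If $v$ and $v+w$ are small, Taylor's formula for $A$ gives
\begin{equation}\label{taylor}
\alpha_z(v+w)=\alpha_z(v)+D\alpha_z(v)w+Q_z(w)+O\Big(\eps_0\int_\kappa^\infty\|S_{\lambda+ic}w\|_*^2\ \frac{d\lambda}\lambda\Big).
\end{equation}

\begin{proposition}[Conservation laws]\label{conserve}
There is an $\eps_1>0$ with the following property. Let $u\in\cH$ obey $\|u\|_{M^s}\le\eps_1$. Then every finite composition of the maps $\Phi_t$ and $B_\kappa$ is defined at $u$, and its value $u'$ is small. Furthermore $\alpha_z(u')=\alpha_z(u)$ for all $z$, and $\|u'\|_{M^s}\sim\|u\|_{M^s}$.
\end{proposition}

\begin{proof}
By \eqref{scaling}, \eqref{Q-equiv}, and \eqref{taylor} with $v=0$, every small $u$ obeys $\sup_z\kappa^{2\gamma}\alpha_z(u)\sim\|u\|_{M^s}^2$. By \eqref{A-inv} the conclusions thus hold for any small $u'\approx u$. By Lemmas \ref{time} and \ref{darboux}, each of our maps is realized by an $L^2$-continuous path along which $\approx$ holds. The claim follows from a continuity argument.
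\end{proof}

\section{Integration over strips}\label{strip-sec}

The functions which we shall need to integrate over horizontal strips are not integrable. However, their non-integrable parts have mean zero in $x$ in a suitable sense. To make this precise, set
$$\|f\|_\cZ:=\|\langle\eta/\xi\rangle^\beta\hat f\|_2;\quad\cB:=\C+\cZ+L^1.$$
Sums of spaces carry the usual infimum norm, and $E_\infty$ denotes the constant part of $E\in\cB$. Both $\cH$ and $\Phigh X^\beta$ are contained in $\cZ$. The tame elements of $\cB$ form an algebra, since $L^2\cdot L^2\subset L^1$.

Let $\chi\in C_c^\infty(\R)$, and fix a bump function $\varphi_0$ with $\varphi_0(0)=1$. For $E\in\cB$ we define
$$\ell_\chi(E):=\lim_{N\to\infty}\int(E-E_\infty)\varphi_0(x/N)\chi(y)\ dx\,dy.$$
These integrals are uniformly bounded functionals on $\cZ$, because $2\beta>1$ gives
$$\int\langle\eta/\xi\rangle^{-2\beta}N^2|\hat\varphi_0(N\xi)|^2\ d\xi\,d\eta\lesssim\int|\xi|N^2|\hat\varphi_0(N\xi)|^2\ d\xi\lesssim1.$$
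They tend to zero on functions whose Fourier transform vanishes near $\xi=0$, and hence on all of $\cZ$. Thus $\ell_\chi$ vanishes on $\C+\cZ$, and is integration against $\chi(y)$ on $L^1$.

For the rest of this section and the next, we fix $\chi$ and a real $\vartheta\in C_c^\infty(\R^2)$ with
$$\int\vartheta=0;\quad|\vartheta(x,y)|\le\chi(y),$$
and allow constants to depend on them. The functional
$$\ell(E):=\ell_\chi(E)+\int\vartheta E$$
is bounded on $\cB$, vanishes on constants, and is \emph{non-negative on non-negative integrable functions}.

We need to estimate $\ell(wW)$ when $w$ is only controlled in the norm $\|\cdot\|_{**}$. Define
$$\|f\|_{\cA_1}:=\|\langle\partial_x\rangle^5f\|_\cZ;\quad\|f\|_{\cA_2}:=\|f\|_1+\|\langle\xi\rangle^4n_f\|_\infty;\quad\cA:=\C+\cA_1+\cA_2.$$
If $f\in\cA_1$ then $\langle\xi\rangle^4n_f\in L^2$. Since $n_{fg}\lesssim n_f*n_g$, the product of two elements of $\cA_1+\cA_2$ lies in $\cA_2$. Thus $\cA$ is a Banach algebra, closed under conjugation. We have $\cA_1+\cA_2\subset X^\beta$, and $\cA$ acts on $X^\beta$ by \eqref{low-1}.

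Let $\cT\subset\cB$ be the sum of $\cA$, of $\Phigh X^\beta$, of the conjugate of $\Phigh X^\beta$, and of the space of series $\sum_jf_j\overline{g_j}$ with $\sum_j\|f_j\|_{X^\beta}\|g_j\|_{X^\beta}<\infty$.

\begin{lemma}[Rough coefficients]\label{pairing}
If $w\in\cZ\cap L^\infty$ and $W\in\cT$, then $wW\in\cB$ and
$$|\ell(wW)|\lesssim\|w\|_{**}\|W\|_\cT.$$
\end{lemma}

\begin{proof}
We have $wW_\infty\in\cZ$ and $w(W-W_\infty)\in L^1$, so
$$\ell(wW)=\int w\chi(W-W_\infty)+\int w\vartheta W.$$
The products $f_j\overline{g_j}$ are acceptable by Proposition \ref{bilinear} and Lemma \ref{low}. For the other terms we note from \eqref{hilbert} that, with $a:=\frac12-\delta$,
\begin{equation}\label{dual}
\Big|\int wf\Big|\lesssim\|w\|_{**}\|(1+|p|+|q|)^a\hat f\|_2\lesssim\|w\|_{**}\big\|(|\xi|+|\xi|^{-1})^an_f\big\|_{L^2_\xi}.
\end{equation}
If $W\in\Phigh X^\beta$, we apply the first inequality to $\chi W\in\Phigh X^\beta$, and Proposition \ref{bilinear} to $\vartheta W$. The conjugate case is the same.

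The last norm in \eqref{dual} is controlled by $\|f\|_{\cA_2}$. This deals with $\vartheta W$ for $W\in\cA$, and with $\chi W$ for $W\in\cA_2$. Finally, if $W\in\cA_1$ then
$$n_{\chi W}(\xi)\lesssim\|\hat W(\xi,\cdot)\|_{L^1_\eta}+\||\eta|^\beta\hat W(\xi,\cdot)\|_{L^2_\eta}\lesssim(|\xi|^{1/2}+|\xi|^\beta)\|\langle\eta/\xi\rangle^\beta\hat W(\xi,\cdot)\|_{L^2_\eta},$$
and \eqref{dual} applies again.
\end{proof}

The function $F$ is too rough in $x$ to be a convenient denominator, so we smooth it. Fix a smooth $k\ge0$ supported in $[0,1]$ with integral one, and put
$$H=H[u]:=k*F=e^{2\Re\Gamma}h,$$
where the convolution is in $x$.

\begin{lemma}[Normalized products]\label{products}
Let $u\in\cH$ be small. Then $\log h$ differs from a constant by $O(\|u\|_*)$ in $\cA$. The functions
$$W_{\sigma,\sigma'}:=H^{-1}\,T_\sigma\psi\,\overline{T_{\sigma'}\psi}$$
lie in $\cT$, and are locally H\"older continuous of order $\delta$ in $(\sigma,\sigma')$. Their norms and local H\"older constants are $O(e^{2|\sigma|+2|\sigma'|})$.
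\end{lemma}

\begin{proof}
By \eqref{jost-est}, $m$ and its $x$-derivatives are $O(\|u\|_*)$ in $\cA$. By \eqref{low-3}, so is $f:=(1-\partial_x^2)^{-3}(|1+\nu|^2-1)$. If $k_0(\sigma):=\int_0^\sigma k$, then \eqref{shift} gives
$$h=\int_0^\infty k_0(\sigma)e^{-2\sigma-2\Re I_\sigma}\big(1+(1-\partial_\sigma^2)^3T_\sigma f\big)\ d\sigma.$$
Integrating by parts in $\sigma$, we see that $h$ is a fixed positive constant plus $O(\|u\|_*)$ in $\cA$. The same then holds for $1/h$, and the claim for $\log h$ follows. Next,
$$W_{\sigma,\sigma'}=h^{-1}e^{-\sigma-\sigma'-I_\sigma-\overline{I_{\sigma'}}}\,(1+T_\sigma\nu)(1+\overline{T_{\sigma'}\nu}).$$
The factor in front is a smooth $\cA$-valued function of $(\sigma,\sigma')$ with the stated growth. The map $\sigma\mapsto T_\sigma\nu\in\Phigh X^\beta$ is H\"older of order $\delta$, since $\beta+\delta\le1-b$. Multiplying out, we obtain the claim.
\end{proof}

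The expression $\ell(\log H)$ is not defined, as $\log H$ need not lie in $\cB$. The following functional takes its place. Let $\Xi(y):=\int_{-\infty}^y\chi$, and put
\begin{equation}\label{P-def}
\cP(u):=\int\vartheta\log H+\ell_\chi(\log h)+2\Im\int\Xi g.
\end{equation}

\begin{lemma}[Increments]\label{increment}
If $u,u'\in\cH$ are small and $E:=\log H[u']-\log H[u]$ lies in $\cB$, then $\cP(u')-\cP(u)=\ell(E)$.
\end{lemma}

\begin{proof}
Use primes for the functions attached to $u'$. The function $E_0:=E-\log h'+\log h=2\Re(\Theta'-\Theta)$ lies in $\cB$, and we must show that $\ell_\chi(E_0)=2\Im\int\Xi(g'-g)$.

As $u$ is real, the equation for $\Theta$ gives $\Re\Theta_y=-\Im(m_x+2m+\Plo g)$. Since $m$, $m_x$ and $\Phigh g$ lie in $\cZ$, we have $\partial_yE_0\in-2\Im(g'-g)+\cZ$. For any $\Xi_0\in C_c^\infty(\R)$, an integration by parts therefore gives
$$\ell_{\Xi_0'}(E_0)=-\ell_{\Xi_0}(\partial_yE_0)=2\Im\int\Xi_0(g'-g).$$
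Take $\Xi_0(y)=\Xi(y)\varphi_0(y/N)$ and let $N\to\infty$. Only integrable functions contribute to either side, so dominated convergence applies.
\end{proof}

In particular, for a small classical solution we have from \eqref{F-t} that
\begin{equation}\label{P-t}
\frac d{dt}\cP(u(t))=\ell(\cK(u(t)));\quad\cK(u):=H^{-1}k*(12|\psi_x|^2-4\partial_x^2|\psi|^2-6u|\psi|^2).
\end{equation}
Here $\cK(u)\in\cB$ depends continuously on $u\in\cH$, since by \eqref{shift} it is an average of products of tame elements of $\cB$. We have no upper bound on $\ell(\cK(u))$ in terms of $\|u\|_{M^s}$, because of the term $|\psi_x|^2$.

\section{A monotonicity formula}

We now come to the main estimate. Roughly speaking, one step of $B_\kappa$ changes $F$ in the same way as the KP-I flow does in time $\tau$, except that $|\psi_x|^2$ is cut off at frequency $\kappa$. The missing part is not small, but it is positive.

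\begin{proposition}\label{monotone}
Let $\kappa\ge10$, and suppose that $u\in\cH$ and $B_\kappa u$ are small. There is a real number $Y_\kappa(u)=O(1/\kappa)$, depending continuously on $u\in\cH$, such that
\begin{align}
\cP(B_\kappa u)-\cP(u)&\le Y_\kappa(u)+C\kappa^{-4},\label{mono-1}\\
Y_\kappa(u)&\le\tau\ell(\cK(u))+C\tau\kappa^{-\delta}.\label{mono-2}
\end{align}
The constants depend only on $s$, $\chi$ and $\vartheta$.
\end{proposition}

\begin{proof}
By Lemma \ref{darboux}(iii), $H[B_\kappa u]/H$ is a positive constant multiple of $1+E$, where
$$E:=H^{-1}k*\Delta;\quad\Delta:=\int_x^{x+2/\kappa}|\psi|^2-T_{-2/\kappa}\frac{|\Omega|^2}G.$$
We will see that $E\in\cB$, and we take $Y_\kappa(u):=\ell(E)$.

\smallskip
{\bf Step 1: Expansion of $|\Omega|^2/G$.}
Fix $(x,y)$, and work in $L^2(\R^+,d\sigma)$. The vector $\Psi(\sigma):=\kappa^{-1/2}T_{\sigma/\kappa}\psi$ has $\|\Psi\|^2=F$. We have $|\Omega|^2/G=\langle\Pi\Psi,\Psi\rangle$, where $\Pi$ is the orthogonal projection onto the span of $T_{\sigma/\kappa}\phi$.

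Use primes for the functions attached to $S_\kappa u$, evaluated at $(\kappa x,\kappa^2y)$. By \eqref{shift}, this span is also that of
$$e_0(\sigma)e^{-I'_\sigma}(1+T_\sigma\nu')=e_0+e_1+e_2,$$
where $e_0:=\sqrt2e^{-\sigma}$ is a unit vector and $e_1:=e_0(T_\sigma\nu'-I'_\sigma)$. Put
$$\omega_0:=\int_0^\infty e^{-\sigma/8}|T_\sigma m'|\ d\sigma+\Big(\int_0^\infty e^{-\sigma}|T_\sigma\nu'|^2\ d\sigma\Big)^{1/2}.$$
As $|I'_\sigma|\le\min(\sigma/8,e^{\sigma/8}\omega_0)$, we have $\|e_1\|\lesssim\omega_0$ and $\|e_2\|\lesssim\omega_0^2$. By \eqref{scaling} and \eqref{jost-est} we have $\omega_0\lesssim\eps_0$ and $\int\omega_0^2\ dx\,dy\lesssim\kappa^{-3-2\gamma}$. The projection onto a vector depends smoothly on the vector, so
$$\frac{|\Omega|^2}G=|\langle\Psi,e_0\rangle|^2+2\Re\Big(\big\langle\Psi,e_1-\langle e_1,e_0\rangle e_0\big\rangle\overline{\langle\Psi,e_0\rangle}\Big)+O(\omega_0^2F).$$
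Modulo multiples of $e_0$ we have $e_1=\frac{e_0}{2\kappa^2}\int_0^\sigma T_{\sigma_3/\kappa}w\ d\sigma_3$, with $w$ as in Lemma \ref{recover}. Thus
\begin{equation}\label{expand}
\frac{|\Omega|^2}G=\frac2\kappa|\tilde\psi|^2+6\tau\Re\int_{(\R^+)^3}k_1\,T_{\sigma_1/\kappa}\psi\,\overline{T_{\sigma_2/\kappa}\psi}\,\overline{T_{\sigma_3/\kappa}w}+O(\omega_0^2F),
\end{equation}
where
$$\tilde\psi:=\int_0^\infty e^{-\sigma}T_{\sigma/\kappa}\psi\ d\sigma;\quad k_1:=2e^{-\sigma_1-\sigma_2}(1_{\sigma_3<\sigma_1}-e^{-2\sigma_3}).$$
Note that $\int k_1=1$ and $|k_1|\lesssim e^{-(\sigma_1+\sigma_2+\sigma_3)/2}$.

\smallskip
{\bf Step 2: The last two terms of \eqref{expand}.}
Since $T_\sigma F\sim H$ for $|\sigma|\le2$, the last term contributes $O(\tau\kappa^{-2\gamma})$ to $E$ in $L^1$.

For the middle term, we have $w\in\cZ\cap L^\infty$. By Lemma \ref{recover}, and since $|\xi|\le|J|$ on a box,
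$$\|T_\sigma\overline w-u\|_{**}\lesssim\kappa^{-\delta}+|\sigma|^\delta.$$
By Lemmas \ref{pairing} and \ref{products} we may therefore replace $\overline w$ by $u$ and remove all translations by multiples of $1/\kappa$, at a cost of $O(\tau\kappa^{-\delta})$. So the middle term contributes
$$-6\tau\,\ell\big(H^{-1}k*(u|\psi|^2)\big)+O(\tau\kappa^{-\delta})$$
to $\ell(E)$. This matches the last term of $\cK(u)$. It is also $O(\tau)$, by the same lemmas.

\smallskip
{\bf Step 3: The main term.}
Let $D:=\kappa^{-1}\partial_x$, so that $T_{-2/\kappa}=e^{2D}$. The remaining part of $\Delta$ is
$$\Delta_0:=\frac2\kappa\Big(\int_0^1e^{2\theta D}|\psi|^2\ d\theta-e^{2D}|\tilde\psi|^2\Big).$$
By Lemma \ref{products}, it contributes $O(1/\kappa)$ to $E$ in $\cT$. Hence $E\in\cB$ and $Y_\kappa(u)=O(1/\kappa)$.

Call a function \emph{negligible} if it has the form $\kappa^{-1}U_1|\tilde\psi|^2+U_2|D\tilde\psi|^2$. Here each $U_j$ is a combination, with bounded total weight, of operators $\partial_x^iT_\sigma$ with $i\le3$ and $|\sigma|\le1$. If $f$ is negligible, then $H^{-1}k*f=O(\kappa^{-\delta})$ in $\cT$. Indeed, we may move $U_1$ and $U_2$ onto $k$ and use Lemma \ref{products}; for the second term we use the H\"older continuity together with
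$$D\tilde\psi=\psi-\tilde\psi=\int_0^\infty e^{-\sigma}(\psi-T_{\sigma/\kappa}\psi)\ d\sigma.$$
We write $\equiv$ for equality up to negligible functions.

From $\psi=(1+D)\tilde\psi$ we have
\begin{equation}\label{squares}
|\psi|^2=(1+D)|\tilde\psi|^2+|D\tilde\psi|^2;\quad|\psi_x|^2=(1+D)|\tilde\psi_x|^2+\kappa^{-2}|\tilde\psi_{xx}|^2.
\end{equation}
By Taylor's formula with integral remainder,
$$\int_0^1e^{2\theta D}d\theta=1+D+O(D^2);\quad(1+D)\int_0^1e^{2\theta D}d\theta-e^{2D}=-\tfrac13D^2+O(D^3).$$
Using these and \eqref{squares}, we obtain
\begin{align*}
\Delta_0/\tau&\equiv12(1+D)|\tilde\psi_x|^2-4\partial_x^2|\tilde\psi|^2\\
&\equiv12|\psi_x|^2-4\partial_x^2|\psi|^2-12\kappa^{-2}|\tilde\psi_{xx}|^2.
\end{align*}
To make the last term integrable, we observe that
$$\kappa^{-2}|\tilde\psi_{xx}|^2-\kappa^{-2}|\tilde\psi_{xx}-\tilde\psi|^2=\kappa^{-2}(\partial_x^2-1)|\tilde\psi|^2-2|D\tilde\psi|^2\equiv0.$$
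By \eqref{shift}, the function $e^{-\Gamma}(\tilde\psi_{xx}-\tilde\psi)$ is tame and has constant part zero. Hence $H^{-1}k*|\tilde\psi_{xx}-\tilde\psi|^2$ is non-negative and integrable, and $\ell$ is non-negative on it. Discarding this term and recalling Step 2, we obtain \eqref{mono-2}.

\smallskip
{\bf Step 4: The logarithm.}
By \eqref{shift}, the positive function $1+E$ is tame. Its constant part is its value for $u=0$, namely
$$1+E_\infty=e^{4/\kappa}\Big(\frac{\kappa-1}{\kappa+1}\Big)^2=1+O(\kappa^{-3}).$$
By concavity,
$$\log(1+E_\infty)+\frac{E-E_\infty}{1+E_\infty}-\log(1+E)$$
is non-negative. It is also integrable, being bounded by a multiple of $|E-E_\infty|^2$. Lemma \ref{increment} now gives
$$\cP(B_\kappa u)-\cP(u)=\ell(\log(1+E))\le\frac{Y_\kappa(u)}{1+E_\infty},$$
and \eqref{mono-1} follows.
\end{proof}

\section{An averaging argument}\label{average-sec}

Proposition \ref{monotone} is one-sided. However, the functionals $\cP$ approximate arbitrary linear functionals, and these may be taken with either sign.

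\begin{lemma}\label{linear}
Let $\varphi\in C_c^\infty(\R^2)$ be real and $K\ge1$. One can choose $\chi$, $\vartheta$ and a number $c_K$ such that
$$\cP(S_Ku)=c_K+\int\varphi u+O(K^{-\delta})$$
for all small $u\in\cH$. The implicit constant depends only on $s$ and $\varphi$.
\end{lemma}

\begin{proof}
Take $\chi_0\in C_c^\infty(\R)$ with $\chi_0(y)\ge|\varphi_x(x,y)|$, and put
$$\varphi^K:=K^{-1}\varphi(x/K,y/K^2);\quad\vartheta:=\partial_x\varphi^K;\quad\chi:=K^{-2}\chi_0(y/K^2).$$
Then $\|\Xi\|_{C^1}\lesssim1$ and $\|\vartheta\|_2\lesssim K^{-1/2}$, and $\int\varphi^KS_Kf=\int\varphi f$ for any $f$. By \eqref{scaling}, \eqref{half-plane} and Lemma \ref{products}, the last two terms of \eqref{P-def} are $O(K^{-\gamma})$. The first term is
$$-2\int\varphi^K-2\Re\int\varphi^K(m+\nu_x)+\int\vartheta(\log h-2\Re\nu).$$
Here the last integral is $O(K^{-1/2})$ by Cauchy-Schwarz. The middle term equals $\Re\int\varphi w$, with $w$ as in Lemma \ref{recover} for $\kappa=K$. The claim follows from that lemma and \eqref{dual}.
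\end{proof}

\begin{proposition}\label{approx}
Let $\varphi\in C_c^\infty(\R^2)$ and $t_0>0$. Let $u$ range over the classical solutions with $\|u(0)\|_{M^s}\le\eps_1$. Then the functions $t\mapsto\int\varphi u(t)$ are equicontinuous, and
$$\lim_{\kappa\to\infty}\ \sup_u\ \sup_{0\le n\tau\le t_0}\Big|\int\varphi\,\big(B_\kappa^nu(0)-u(n\tau)\big)\Big|=0.$$
\end{proposition}

\begin{proof}
We may take $\varphi$ real. By Proposition \ref{conserve} and Lemma \ref{darboux}, each $u_j(t):=B_\kappa^ju(t)$ is a small classical solution, and so are its Darboux transforms. Fix $\chi$ and $\vartheta$ for the moment. Applying \eqref{mono-2} with $\kappa=10$ and using \eqref{P-t}, we get
\begin{equation}\label{semi}
\frac d{dt}\cP(u_j(t))\ge-C.
\end{equation}

We cannot sum Proposition \ref{monotone} directly, because $\ell(\cK)$ may vary greatly over a time $\tau$. We therefore average in time. Let $\omega\in C_c^\infty(\R)$ be non-negative with integral one, and put
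$$a_j:=\int\omega(t)\,\cP\big(u_j(t+(n-j)\tau)\big)\ dt.$$
Fix $j$, and write $v(t):=u_j(t+(n-j-1)\tau)$ and $Y(t):=Y_\kappa(v(t))$. By \eqref{P-t} and Proposition \ref{monotone},
\begin{align*}
a_{j+1}-a_j&=\int\omega(t)\big[\cP(B_\kappa v(t))-\cP(v(t+\tau))\big]\ dt\\
&\le\int\omega(t)\Big[Y(t)-\frac1\tau\int_t^{t+\tau}Y\Big]\ dt+C\tau\kappa^{-\delta}.
\end{align*}
The last integral is at most $\tau\|\omega'\|_1\|Y\|_\infty=O(\tau/\kappa)$. Summing in $j$, we conclude that
\begin{equation}\label{summed}
\int\omega(t)\big[\cP(u_n(t))-\cP(u(t+n\tau))\big]\ dt\le C_\omega\,n\tau\,\kappa^{-\delta}.
\end{equation}

Now fix $K$, and take $\chi,\vartheta$ from Lemma \ref{linear}. We apply \eqref{semi} and \eqref{summed} to the rescaled solution $S_Ku(t/K^3)$, noting that $S_KB_\kappa=B_{\kappa/K}S_K$. Doing the same for $-\varphi$, we obtain
$$\Big|\int\varphi\,(u_j(t)-u_j(t'))\Big|\le CK^{-\delta}+C_K|t-t'|$$
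for all $j$, and
$$\Big|\int\omega(t)\int\varphi\,\big(u_n(t)-u(t+n\tau)\big)\ dt\Big|\le CK^{-\delta}+C_{K,\omega}\,t_0\,\kappa^{-\delta}$$
for any $\omega$ as above. Here $\kappa\ge10K$, and $C$ depends only on $s$ and $\varphi$. The first estimate gives the equicontinuity. For the limit, take $K$ large, then take $\omega$ supported sufficiently near the origin, and then let $\kappa\to\infty$.
\end{proof}

\begin{corollary}[Weak well-posedness]\label{weak}
The flow $\Phi$ extends to a group of maps on $\overline M^s$ which obeys \eqref{global-bound}. If $u_n\to u$ weakly and $t_n\to t$, then $\Phi_{t_n}u_n\to\Phi_tu$ weakly.
\end{corollary}

\begin{proof}
For classical solutions, \eqref{global-bound} follows from Proposition \ref{conserve} and \eqref{scaling}, with $\kappa\sim(1+\|u_0\|_{M^s})^{1/\gamma}$.

Let $u_n\in\cH$ converge weakly, and let $t_n\to t$. We claim that $\Phi_{t_n}u_n$ converges weakly. By scaling we may assume $\|u_n\|_{M^s}\le\eps_1$. By equicontinuity and the symmetry $(t,x)\mapsto(-t,-x)$ we may assume $t_n=t>0$. Choose $\kappa$ large with $t=j\tau$ for an integer $j$. By Lemma \ref{darboux}(ii) and Proposition \ref{conserve}, $B_\kappa^ju_n$ converges weakly. By Proposition \ref{approx}, $\int\varphi\,\Phi_tu_n$ is therefore a Cauchy sequence for each test function $\varphi$. This proves the claim.

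The elements of $\cH$ are weakly dense in each ball of $\overline M^s$, and these balls are metrizable. So the claim gives a unique weakly continuous extension. The bound and the group law pass to the limit.
\end{proof}

\section{From weak to strong continuity}\label{strong-sec}

We now prove Theorem \ref{main}. By scaling and \eqref{global-bound} we may assume that all functions below have $M^s$ norm at most $\eps_1$. The point is that a failure of strong convergence would be visible in the conserved quantities $\alpha_z$.

Suppose that $v_n\to v$ weakly, and that $\alpha_z(v_n)$ converges for each $z=\kappa+ic$. Put $w_n:=v_n-v$ and
$$d:=\sup_{|J|\ge1}|J|^s\limsup_n\|(w_n)_J\|_2;\quad e(z):=\kappa^{2\gamma}\limsup_nQ_z(w_n).$$
Then $e\ge0$ and $\sup_ze(z)\gtrsim d^2$. Because of the factor $\langle J\rangle^{-\delta}$, the part of $w_n$ outside a large box is uniformly small in the norm $\|S_z\cdot\|_*$, for each fixed $z$. It follows that $\limsup_n\|S_zw_n\|_*\lesssim\kappa^{-\gamma}d$. It also follows that every linear functional bounded in this norm tends to zero on $w_n$, so that $D\alpha_z(v)w_n\to0$ by dominated convergence. From \eqref{taylor} and Fatou's lemma we get
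\begin{equation}\label{defect}
\kappa^{2\gamma}\big(\lim_n\alpha_z(v_n)-\alpha_z(v)\big)=e(z)+O(\eps_0d^2).
\end{equation}
In particular $\alpha_z$ is continuous under convergence on boxes.

\smallskip
{\bf Step 1: Conservation for rough data.}
Let $u\in\overline M^s$ and $v:=\Phi_tu$. Choose $u_n\in\cH$ converging to $u$ on boxes, and let $v_n:=\Phi_tu_n$. Then $v_n\to v$ weakly, and $\alpha_z(v_n)=\alpha_z(u_n)\to\alpha_z(u)$. So \eqref{defect} gives
$$\kappa^{2\gamma}(\alpha_z(u)-\alpha_z(v))=e(z)+O(\eps_0d^2).$$
Since $u=\Phi_{-t}v$, we may interchange $u$ and $v$, obtaining the same identity with the opposite sign on the left and with some $e',d'$. Adding the two gives $e+e'=O(\eps_0(d^2+d'^2))$. Hence $d=d'=0$ and $e=e'=0$, and so $\alpha_z(\Phi_tu)=\alpha_z(u)$.

\smallskip
{\bf Step 2: Convergence on boxes.}
Now let $u_n\to u$ in $M^s$ and $t_n\to t$. Put $v_n:=\Phi_{t_n}u_n$ and $v:=\Phi_tu$. By Corollary \ref{weak} and Step 1, \eqref{defect} applies and its left-hand side vanishes. Thus $d^2\lesssim\eps_0d^2$, and $v_n\to v$ on boxes.

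\smallskip
{\bf Step 3: Large and distant boxes.}
Put
$$d_\infty:=\limsup_{\langle J\rangle\to\infty}\ \sup_n|J|^s\|(v_n)_J\|_2.$$
The corresponding quantity for $u_n$ is zero. If $\langle J\rangle$ is bounded, $|J|\ge1$ and $|z|\to\infty$, then $\langle\kappa J-c\rangle\to\infty$. Hence
$$\limsup_{|z|\to\infty}\ \sup_n\kappa^\gamma\|S_zv_n\|_*\le d_\infty,$$
and similarly for $u_n$. Since $A(1,\cdot)=O(\|\cdot\|_*^2)$, the latter gives $\kappa^{2\gamma}\alpha_z(u_n)\to0$ as $|z|\to\infty$, uniformly in $n$. By Step 1 and \eqref{taylor} at the origin, we conclude that
$$d_\infty^2\lesssim\limsup_{|z|\to\infty}\ \sup_n\kappa^{2\gamma}Q_z(v_n)\lesssim\eps_0d_\infty^2.$$
So $d_\infty=0$. Together with Step 2 this shows that $v_n\in M^s$ and $v_n\to v$ in $M^s$. This proves Theorem \ref{main} for $s<0$; the uniqueness follows from the density of $\cH$.

\smallskip
Finally we consider $s=0$, using the flow just constructed in $M^{-1/4}$. If $u\in L^2$, then approximation by classical solutions gives $\|\Phi_tu\|_2\le\|u\|_2$. By the group law equality holds. If $u_n\to u$ in $L^2$ and $t_n\to t$, then $\Phi_{t_n}u_n\to\Phi_tu$ weakly in $L^2$ and the norms converge. The convergence is therefore strong, and the proof is complete.

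\section{Sharpness}\label{sharp-sec}

We prove Proposition \ref{sharp} using explicit Darboux transforms of the zero solution. The idea is that a very fast wave of critical size changes a slow wave by a fixed amount as it passes through. By translating and scaling in time, we may use the times $-1$ and $1$ in place of $0$ and $1$. We may also assume $-1\le s<-1/2$.

For $f\in C_c^\infty(\R)$, the wave
$$\psi_f:=\int e^{i(\lambda x-\lambda^2y+4\lambda^3t)}f(\lambda)\ d\lambda$$
solves \eqref{lax-y} and \eqref{lax-t} with $u=0$. For each $t$ it obeys the Strichartz estimate $\|\psi_f\|_{L^6_{x,y}}\lesssim\|f\|_2$. By Plancherel's theorem (cf.\ \cite{ot}) we also have, for $a\in\R$,
\begin{equation}\label{ozawa}
\|\partial_x(\psi_f\overline{\psi_{f'}})\|_{H^{a,0}}^2=C\iint|\lambda-\lambda'|\langle\lambda-\lambda'\rangle^{2a}|f(\lambda)|^2|f'(\lambda')|^2\ d\lambda\,d\lambda'.
\end{equation}
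Put $G_f:=1+\int_{-\infty}^x|\psi_f|^2$ and
\begin{equation}\label{explicit}
u_f:=2\partial_x^2\log G_f=\frac{2\partial_x|\psi_f|^2}{G_f}-\frac{2|\psi_f|^4}{G_f^2}.
\end{equation}
The function $G_f$ obeys \eqref{F-t}, so the computation in Lemma \ref{darboux}(iv) shows that $u_f$ solves \eqref{kp}. Every spatial derivative of $G_f$ is a sum of products $\psi_{f'}\overline{\psi_{f''}}$. Such products lie in $L^4\cap L^\infty$, and their $x$-derivatives lie in $L^2$. Thus $u_f$ is a classical solution.

Fix $f$ supported in $[1,2]$ with $\|\psi_f\|_{L^2_x}=1$, and let $f_N:=N^{-1/2}f(\cdot/N)$. We take $u:=u_f$ and $u_N:=u_{f+f_N}$. At $t=\pm1$, van der Corput's lemma gives $\|\psi_{f_N}\|_\infty\lesssim N^{-1/2}$. For fixed $y$, non-stationary phase shows that all but $o(1)$ of the $L^2_x$ mass of $\psi_{f_N}$ lies in the region $\pm x\le-N^2$. Hence, pointwise and boundedly,
$$G_{f+f_N}(-1)\to G_f(-1);\quad G_{f+f_N}(1)\to1+G_f(1).$$
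Thus $u_N(1)\to2\partial_x^2\log(1+G_f(1))$ in distributions. This is not $u(1)$, since $\log((1+G_f)/G_f)$ is bounded and non-constant in $x$.

It remains to show that $u_N(-1)\to u(-1)$ in $H^{s,0}$. At this time $1/G_{f+f_N}$ is uniformly bounded and uniformly Lipschitz in $x$, and so is a uniformly bounded multiplier on $H^{s,0}$. Since $s<-1/2$, \eqref{ozawa} shows that $\partial_x(|\psi_{f+f_N}|^2-|\psi_f|^2)\to0$ in $H^{s,0}$. Also $\psi_{f_N}\to0$ in $L^8$, by the $L^6$ and $L^\infty$ bounds. We may therefore replace $\psi_{f+f_N}$ by $\psi_f$ in the numerators of \eqref{explicit}. The resulting functions converge to $u(-1)$ in $L^2$ by dominated convergence, and the proposition follows.

\end{document}
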